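\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\R{{\mathbb R}}
\newcommand\eps{{\varepsilon}}
\newcommand\HH{{\mathsf H}}
\newcommand\DD{{\mathsf D}}
\newcommand\LL{{\mathcal L}}
\newcommand\NN{{\mathcal N}}
\newcommand\RR{{\mathcal R}}
\newcommand\EE{{\mathcal E}}
\newcommand\cA{{\mathcal A}}
\newcommand\ee{{\mathrm e}}
\newcommand\dimp{\dim_{\mathcal P}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}

\title{Junctions and generic regularity of the free boundary\\ in segregated parabolic reaction-diffusion systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

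\begin{abstract}
We describe the free boundary of segregated solutions to strongly competing reaction-diffusion systems, in every dimension. The singular set has locally finite parabolic Minkowski content of codimension two. Outside a set of codimension three it consists of junctions with a unique blow-up, and the triple junctions are smooth in space and time. Our main result is that, for generic data, only smooth interfaces and smooth triple junctions occur outside a closed set of codimension three. The same statement holds for harmonic maps into a star-shaped tree, where generic regularity was known only in the plane.
\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$ be a domain, with $n\ge2$, and write $\HH=\partial_t-\Delta$. We study the free boundary of the nonnegative solutions $u=(u_1,\dots,u_k)$ of
\begin{equation}\label{sys}
\begin{cases}
\HH u_i\le f_i(u_i),\\[2pt]
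\HH\Big(u_i-\sum\limits_{j\ne i}u_j\Big)\ge f_i(u_i)-\sum\limits_{j\ne i}f_j(u_j),\\[2pt]
u_iu_j=0\quad\text{for } j\ne i,
\end{cases}
\qquad\text{in }\Omega\times(0,T),\quad i=1,\dots,k.
\end{equation}
These inequalities govern $k$ diffusing populations that cannot coexist. They arise as the limit, for $\beta\to+\infty$, of the Lotka--Volterra ($p=1$) and Gross--Pitaevskii ($p=2$) systems
\begin{equation}\label{LV}
\HH v_i=f_i(v_i)-\beta\,v_i\sum_{j\ne i}v_j^{\,p},
\end{equation}
see \cite{WZ,DWZ1,DWZ2}. For $f_i=0$ they describe the harmonic map heat flow into a star-shaped tree. Audrito, Serra and Tilli \cite{AST} obtained global solutions of \eqref{sys} by a minimization procedure, and conjectured that the free boundary $\{u=0\}$ has regularity and stratification properties.

The expected picture is that of a moving foam: smooth interfaces meet in threes at $120^\circ$ along smooth junctions, and everything else has codimension three. This picture fails for some solutions. For any $m\ge3$, the nodal sectors of $\re(x_1+ix_2)^{m/2}$ carry a stationary solution in which $m$ interfaces meet in codimension two. So there are two problems: to describe the free boundary of \emph{every} solution, and to decide whether the foam picture is correct for \emph{generic} data.

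Let us first recall what is known. In the \emph{elliptic} case the free boundary is a smooth hypersurface outside a set of dimension $n-2$, by work of Gromov and Schoen \cite{GS}, Caffarelli and Lin \cite{CL} and Tavares and Terracini \cite{TT}. The planar case was described by Conti, Terracini and Verzini \cite{CTV}. Alper \cite{Al} proved that the singular set is rectifiable and has finite measure. Krummel and Wickramasekera \cite{KW}, working with two-valued harmonic functions, proved that blow-ups are unique at $\mathcal H^{n-2}$-almost every singular point. Soave and Terracini \cite{ST} identified the lowest singular frequency. The regularity of triple junctions is due to Ognibene and Velichkov \cite{OV}; see also \cite{KW,Kr} for the two-valued setting, where analyticity is known, and \cite{Tj} for tetrahedral points. The only genericity theorem we know of is the planar one of Lanzara, Montefusco, Nesi and Spadaro \cite{LMNS}, whose proof uses holomorphic functions.

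In the \emph{parabolic} case, dimension bounds and the regularity of flat interfaces were studied, for \eqref{sys} or closely related flows, in \cite{CKL,DWZ1,DWZ2,Sn}. Lipschitz regularity of heat flows into CAT(0) spaces was recently proved in \cite{LSSW,ZZ}, and uniqueness and long-time behaviour for \eqref{sys} in \cite{LV}. For a single linear equation, measure estimates for nodal and singular sets are due to Huang and Jiang \cite{HJ} and to Hallgren, Koirala and Ma \cite{HKM}. We are not aware of any earlier regularity result for the moving junctions of \eqref{sys}.

We address both problems, in every dimension. Theorems \ref{size} and \ref{structure} describe every solution up to a set of codimension three, and Theorem \ref{generic} establishes the foam picture for generic data. The proofs rest on three ideas, which we now describe informally.

The measure estimates follow the scheme of Naber and Valtorta \cite{NV}. We replace their Reifenberg theorem (see \cite{Ko} for a parabolic version) by an elementary inequality, which comes from the positive definiteness of the Gaussian kernel.

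The uniqueness of blow-ups uses linearization at cylindrical cones, as in Simon \cite{Si1} and in \cite{KW}. The distance from the cylinders grows very slowly from one scale to the next, and it drops at each scale where the singular set is far from all algebraic hypersurfaces of the axis. Outside a set of codimension three, a positive proportion of the scales are of this second kind.

Finally, we show that the difference of two solutions with a junction at the same point cannot decay much more slowly than the solutions themselves. For $m\ge4$ the linearized equation has a slowly decaying solution that is not a translation, and by unique continuation it can be excited from the data. The perturbation parameter is then a Lipschitz function of the position along the junction, and the coarea formula removes one dimension. Slowly decaying Jacobi fields play a similar role for minimal hypersurfaces \cite{HS,LW}, and slicing a family of singular sets is familiar from the obstacle problem \cite{FRS}. Here, however, we have neither ordered families of solutions nor positive Jacobi fields.

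Section \ref{mainres} contains the setting and the statements, and Section \ref{basic} the basic estimates. The size of the free boundary is estimated in Section \ref{packing}. Junctions of any order are studied in Section \ref{junctions}, and triple junctions in Section \ref{triple}. The main result is proved in Section \ref{gen}. Section \ref{comments} treats the elliptic problem and lists some open questions.

\section{Functional setting and main results}\label{mainres}

We write $\Omega_T=\Omega\times(0,T)$, with $T<\infty$, and we assume that
\begin{equation}\label{hypf}
f_i\in C^1([0,\infty)),\qquad f_i(0)=0,\qquad |f_i'|\le L.
\end{equation}
The last condition is no restriction for bounded solutions, so logistic reactions are included. A vector of $\R^k$ is \emph{segregated} if it is nonnegative and has at most one nonzero entry. On $\R^k$ we use the $\ell^1$ norm, so that $|u-v|$ is the distance in the tree. We set $\widehat u_i=u_i-\sum_{j\ne i}u_j$ and $f(u)=(f_i(u_i))_i$.

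A \emph{solution} is a locally bounded segregated map that satisfies \eqref{sys} in distributions. Solutions are locally Lipschitz (Lemma \ref{lip}). We call $u$ \emph{nontrivial} if $u(\cdot,t)\not\equiv0$ for every $t$. The free boundary is $\Gamma=\{u=0\}$. A point $z\in\Gamma$ is \emph{regular} if only two components $u_i,u_j$ are present near $z$ and $\nabla(u_i-u_j)(z)\neq0$, where $\nabla$ is the spatial gradient. The other points of $\Gamma$ form the closed \emph{singular set} $\Sigma$. Time slices are denoted by $\Gamma_t$ and $\Sigma_t$.

For $z=(x,t)$ let $Q_r(z)=B_r(x)\times(t-r^2,t+r^2)$ and $\Lambda_rz=(rx,r^2t)$. Homogeneity always refers to the dilations $\Lambda_r$. The cylinders $Q_r(z)$ are the balls of the parabolic distance, and $\dimp$ is the corresponding Hausdorff dimension. Thus $\dimp\Omega_T=n+2$. We set
\[
M(z,r)=\sup_{Q_r(z)}|u|,\qquad u_{z,r}=\frac{u(z+\Lambda_r\,\cdot)}{M(z,r)} .
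\]
A \emph{blow-up} at $z$ is a locally uniform limit of $u_{z,r_j}$ with $r_j\to0$.

For $m\ge3$, an \emph{$m$-junction} is a time-independent segregated map $U$ such that, in suitable orthonormal coordinates $x=(\zeta,y)\in\mathbb C\times\R^{n-2}$,
\[
|U|=a\,|\re\zeta^{m/2}|,\qquad a>0,
\]
where each of the $m$ sectors carries one component and adjacent sectors carry different components. It is a solution with $f=0$, and its singular set is the \emph{axis} $\{\zeta=0\}\subset\R^{n+1}$. We let $\Sigma_m$ be the set of points where the blow-up is unique and is an $m$-junction, and $\Sigma_*=\Sigma\setminus\bigcup_{m\ge3}\Sigma_m$.

Our first theorem bounds the size of the free boundary.

\begin{thm}\label{size}
Let $u$ be a nontrivial solution and let $K\subset\Omega_T$ be compact. There is a constant $C$ such that, for all $r\in(0,1)$ and all $t$, the set $(\Gamma\cap K)_t$ is covered by $Cr^{1-n}$ balls of radius $r$, and $\Sigma\cap K$ is covered by $Cr^{-n}$ cylinders of radius $r$. In particular $\Gamma_t$ has locally finite $\mathcal H^{n-1}$ measure for every $t$, and $\Sigma_t$ has locally finite $\mathcal H^{n-2}$ measure for a.e.\ $t$.
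\end{thm}

The second one describes its structure.

\begin{thm}\label{structure}
Let $u$ be a nontrivial solution.
\begin{itemize}
\item[(i)] $\Gamma\setminus\Sigma$ is a $C^\infty$ hypersurface of space-time.
\item[(ii)] $\Sigma_3$ is open in $\Sigma$, and is locally a graph $\zeta=h(y,t)$ with $h\in C^\infty$. Near each of its points exactly three components are present. They are separated by three smooth interfaces, whose spatial normals extend continuously to $\Sigma_3$, where the interfaces meet at $120^\circ$.
\item[(iii)] Each $\Sigma_m$ is covered by countably many graphs $\zeta=h(y,t)$, in suitable coordinates, with $h$ Lipschitz in both $y$ and $t$.
\item[(iv)] $\dimp\Sigma_*\le n-1$.
\end{itemize}
\end{thm}

The bound in (iv) is attained by the positive and negative parts of $x_1^2+2t$.

To state the main result we consider either of the following situations:
\begin{itemize}
\item[(A)] $\Omega$ is bounded and smooth and $\omega=(B\cap\partial\Omega)\times(0,T)$, where $B$ is an arbitrarily small ball centred on $\partial\Omega$;
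\item[(B)] $\Omega=\R^n$ and $\omega=\{x_1>0\}\times\{0\}$.
\end{itemize}
Let $g$ be a bounded, continuous, segregated datum on the parabolic boundary, with $g_1\ge c_0>0$ on $\omega$. We perturb only the first component, and only on $\omega$. Let $\mathcal X$ be the closure of $C_c^\infty(\omega)$ under uniform convergence of all derivatives, a separable Fr\'echet space, and let $\mathcal X_0=\{\psi\in\mathcal X:\sup|\psi|<c_0\}$. For $\psi\in\mathcal X_0$ there is a unique bounded solution $u^\psi$ that attains the datum $g+\psi e_1$ continuously (Lemma \ref{exist}).

We call a subset of $\mathcal X_0$ \emph{negligible} if it is covered by countably many closed sets, each of which meets all lines parallel to some fixed vector in sets of length zero. A negligible set is both meagre and Haar null.

\begin{thm}\label{generic}
In cases {\rm(A)} and {\rm(B)}, for every $\psi\in\mathcal X_0$ outside a negligible set, the solution $u^\psi$ satisfies
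\[
\dimp(\Sigma\setminus\Sigma_3)\le n-1 .
\]
Hence, outside a closed set of parabolic codimension at least three, its free boundary consists of smooth interfaces and smooth triple junctions.
\end{thm}

\begin{remark}
By slicing, the exceptional set has dimension at most $n-3$ at almost every time if $n\ge3$. If $n=2$ it is empty outside a set of times of Hausdorff dimension at most $1/2$. At all other times the free boundary is a network with triple junctions only.
\end{remark}

\section{Basic estimates}\label{basic}

The tools of this section are known in various forms. The inequality for the distance of two solutions appears in \cite{WZ,ZZ,LV}. Lemma \ref{clean} is a clean-up lemma, as in \cite{GS,CKL}. The frequency function is Poon's \cite{Po}, see also \cite{Sn,LSSW}. We give proofs, because we need local and quantitative statements for all solutions of \eqref{sys}.

\begin{lemma}\label{lip}
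Solutions are continuous. If $u,v$ are solutions with reaction terms $f,\tilde f$, then
\begin{equation}\label{kato}
\HH|u-v|\le|f(u)-\tilde f(v)| .
\end{equation}
If $Lr^2\le1$, then $r|\nabla u|+r^2|\partial_tu|\le CM(z,2r)$ in $Q_r(z)$.
\end{lemma}

\begin{proof}
Locally $u_i-Ct$ is subcaloric and $\widehat u_i+Ct$ is supercaloric. Define $u$ at every point as the limit of its means over heat balls. Then $u_i$ is upper and $\widehat u_i$ is lower semicontinuous \cite{Wa}. If $u_i(z)>0$, upper semicontinuity forces $u_i>0$ on a fraction of the heat ball that tends to one, so $u_j(z)=0$ for $j\ne i$. Thus $u_i=\widehat u_i^{\,+}$ everywhere, and $u_i$ is continuous. In $\{u_i>0\}$ we have $\HH u_i=f_i(u_i)$.

Near a point where $u_i>v_i$ we have $|u-v|=u_i-\widehat v_i$, and \eqref{kato} follows from \eqref{sys}. By symmetry \eqref{kato} holds in $\{u\neq v\}$, and hence everywhere by truncation.

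For the last claim let $r=1$ and $M(z,2)=1$. Caccioppoli's inequality bounds $\nabla u$ in $L^2_{\rm loc}$. The quotients $|u(x+se,t)-u(x,t)|/|s|$ are subsolutions of $\HH-L$. So they are locally bounded, and their gradients are bounded in $L^2_{\rm loc}$. This bounds $\nabla u$ in $L^\infty_{\rm loc}$ and $1_{\{u_i>0\}}D^2u_i$ in $L^2_{\rm loc}$. By the equation, $\partial_t(u_i-\eps)^+$ is bounded in $L^2_{\rm loc}$ uniformly in $\eps$. We can now repeat the argument with difference quotients in time.
\end{proof}

We often use the following consequence of the local maximum principle. If $g_j\ge0$ are uniformly bounded, $\HH g_j\le o(1)$ and $g_j\to g$ a.e., then
\begin{equation}\label{sup}
\limsup_j\,\sup_{Q_r}g_j\le C(n)\sup_{Q_{2r}}g .
\end{equation}

\begin{lemma}\label{clean}
Let $u^l\to u$ locally uniformly, where $u^l,u$ are solutions whose reaction terms satisfy \eqref{hypf} with the same $L$. Let $z\notin\Sigma(u)$. Then, in a fixed neighbourhood of $z$ and for large $l$, the solution $u^l$ has no singular points and has only the components that $u$ has.
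\end{lemma}

\begin{proof}
We may assume that $z$ is a regular point between $u_1$ and $u_2$. For an affine function $\ell$ of $x$ put $P_\ell=\ell^+e_1+\ell^-e_2$. We claim that there are $\theta,\delta_0>0$ with the following property. Let $v$ be a solution in $Q_1$ with
\[
|v-P_\ell|\le\delta\le\delta_0,\qquad L\le\delta_0\delta,\qquad |\ell(0)|\le1,\qquad \tfrac12\le|\nabla\ell|\le2 .
\]
Then $|v-P_{\ell'}|\le\theta^{3/2}\delta$ in $Q_\theta$, for some affine $\ell'$ with $|\ell-\ell'|\le C\delta$ in $B_1$.

Indeed, consider a sequence with $\delta_0\to0$. The functions $(\widehat v_1-\ell)/\delta$ and $(-\widehat v_2-\ell)/\delta$ are bounded by $1$ and agree outside $\{|\ell|\le\delta\}$. Up to $o(1)$, the first is supercaloric and the second is subcaloric. A subsequence of both therefore converges a.e.\ to a caloric function $w$. Take $\ell'=\ell+\delta(w(0)+\nabla w(0)\cdot x)$. By \eqref{kato} and \eqref{sup}, $|v-P_{\ell'}|\le C\theta^2\delta$ in $Q_\theta$, which proves the claim.

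At a point where $v_1=v_2=0$ we have $|v-P_\ell|=|v|+|\ell|$. About such a point the claim can thus be iterated indefinitely, and it gives $v=0$ there. After a fixed rescaling, the claim applies to $u^l$ about every point near $z$. Hence $u_i^l=0$ near $z$ for $i\ge3$. Then $\HH(u_1^l-u_2^l)$ is bounded, so $\nabla(u_1^l-u^l_2)$ converges uniformly.
\end{proof}

On $\RR=\Omega_T\setminus\Sigma$ at most two components are present locally, and $\varphi=u_i-u_j$ is defined up to a locally constant sign. These signs define a flat real line bundle over $\RR$, of which $\varphi=\varphi_u$ is a section. The word \emph{section} always refers to this bundle. Locally $\HH\varphi=f_i(\varphi^+)-f_j(\varphi^-)$, so the first derivatives of $\varphi$ solve
\[
\LL w:=\HH w-Vw=0,\qquad V=f_i'(u_i)\ \text{ on }\{u_i>0\}.
\]
By Lemma \ref{clean}, a solution $v$ close to $u$ defines a section $\varphi_v$ of the same bundle over any given compact subset of $\RR$, and $|\varphi_u-\varphi_v|=|u-v|$ there.

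For $z=(x_z,t_z)$ we write $Z_z=(x-x_z)\cdot\nabla+2(t-t_z)\partial_t$.

\begin{prop}\label{freq}
Let $u$ be nontrivial. Every point has a compact neighbourhood $K$ for which there are $r_0,C>0$ and a continuous function $\NN:K\times(0,8r_0]\to[0,C]$, nondecreasing in $r$, with the following properties. For $z=(x,t)\in K$ and $r\le r_0$ we have $W(z,r):=\NN(z,8r)-\NN(z,r)\ge r$, and
\begin{itemize}
\item[(a)] $0<M(z,2r)\le C\sup_{B_r(x)}|u(\cdot,t)|$;
\item[(b)] $|Z_zu-\NN(z,r)u|\le CM(z,r)\,W(z,r)^{1/2}$ a.e.\ in $Q_r(z)$;
\item[(c)] if $r_j\to0$ and $u_{z_j,r_j}$ converges to a $\gamma$-homogeneous map, then $\NN(z_j,r_j)\to\gamma$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: variational identities.} Let $B_{4R}(x_0)\Subset\Omega$, let $\chi$ be a cut-off function supported in this ball and equal to $1$ on $B_{3R}(x_0)$, and set
\[
v=\chi u,\qquad F_i=\chi f_i(u_i)-2\nabla\chi\cdot\nabla u_i-u_i\Delta\chi,\qquad \mu_i=F_i-\HH v_i .
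\]
By \eqref{sys}, the $\mu_i$ are nonnegative measures carried by $\{v=0\}$, and $\mu_i\le\sum_{j\ne i}\mu_j$. Let $w$ be Lipschitz, segregated and equal to $v$ outside a compact set. Then $\sum_i\widehat w_i\mu_i=\sum_iw_i(\mu_i-\sum_{j\ne i}\mu_j)\le0$. Test $\mu_i$ with $\widehat w_i-\widehat v_i$ and use $\sum_i\nabla v_i\cdot\nabla\widehat w_i\le|\nabla v||\nabla w|$. This gives
\[
0\le\iint\Big\{\tfrac12|\nabla w|^2-\tfrac12|\nabla v|^2+\sum_i(\partial_tv_i-F_i)(\widehat w_i-\widehat v_i)\Big\}.
\]
Take $w=(1+\eps\eta)\,v\circ({\rm id}+\eps X)$, with a test function $\eta$ and a compactly supported space-time vector field $X$, and differentiate at $\eps=0$. We obtain exactly the identities that follow formally from multiplying $\HH v=F$ by $\eta v+X\cdot\nabla_{x,t}v$ and integrating by parts.

\emph{Step 2: monotonicity.} Assume for now that $u(\cdot,t_0)\not\equiv0$ in $B_{R/2}(x_0)$. Let $z=(x,t)$ with $x\in B_{R/2}(x_0)$ and $t$ near $t_0$. Put $\mathsf v(y,r)=v(x+ry,t-r^2)$ and $\mathsf F(y,r)=2r^2F(x+ry,t-r^2)$. A dot denotes $r\partial_r$, and norms are taken in $L^2(e^{-|y|^2/4}dy)$. Let $I=\|\mathsf v\|^2$, $D=2\|\nabla\mathsf v\|^2$ and $N=D/I$. Step 1 gives
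\[
D=\langle\dot{\mathsf v}+\mathsf F,\mathsf v\rangle,\qquad \dot D=2\langle\dot{\mathsf v}+\mathsf F,\dot{\mathsf v}\rangle .
\]
By the continuity of $u$ we have $I\ge ce^{-R^2/4r^2}$ for small $r$. The terms containing derivatives of $\chi$ are much smaller than this, so $\|\mathsf F\|^2\le Cr^4I$. Therefore
\[
\dot I/I=2N+O(r^2),\qquad
\dot N=\frac2I\langle\dot{\mathsf v}-N\mathsf v+\mathsf F,\dot{\mathsf v}-N\mathsf v\rangle\ge\frac{\|\dot{\mathsf v}-N\mathsf v\|^2}{I}-Cr^4 .
\]
Thus $N$ is bounded, $I(z,r)$ and $I(z,2r)$ are comparable, and $I\ge cr^C$. Define
\[
\NN(z,r)=\tfrac12\log_2\frac{I(z,2r)}{I(z,r)}+r .
\]
For small $r$ this is continuous, bounded, nonnegative and nondecreasing in $r$. Moreover $W\ge r$, and $|N(z,\rho)-\NN(z,r)|\le CW(z,r)$ for $2r\le\rho\le8r$. Hence
\begin{equation}\label{defect}
\int_{2r}^{8r}\|\dot{\mathsf v}-\NN(z,r)\mathsf v\|^2\,\frac{d\rho}\rho\le C\,I(z,r)\,W(z,r).
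\end{equation}

\emph{Step 3: pointwise bounds.} Let $g\ge0$ be bounded, with $\HH g\le Cr^{-2}g$. Duhamel's formula for $\chi g$ and the Cauchy--Schwarz inequality give, for a.e.\ $\rho\in(2r,8r)$,
\begin{equation}\label{duh}
\sup_{Q_r(z)}g\le C\|(\chi g)(x+\rho\,\cdot,t-\rho^2)\|+Ce^{-c/r^2}\sup g .
\end{equation}
With $g=|u|$ we get $M(z,r)^2\le CI(z,r)$. It follows that $|\mathsf v(y,r)|^2\le C(1+|y|)^CI(z,r)$. So, for a large constant $A$, the region $|y|>A$ carries at most half of $I$, and
\[
I(z,r)\le C\sup_{B_{Ar}(x)}|u(\cdot,t-r^2)|^2 .
\]
Thus $I$ and $M^2$ are comparable. The same inequality, with centre $(x,t+r^2/A^2)$ and radius $r/A$, gives (a). In particular the zero set of $u(\cdot,t_0)$ has no interior point in $B_{R/2}(x_0)$. This shows that its interior is closed in $\Omega$, hence empty. The assumption of Step 2 therefore always holds.

Let $a=\NN(z,r)$. Apply \eqref{kato} to $u$ and $\lambda^{-a}u(z+\Lambda_\lambda(\cdot-z))$, and let $\lambda\to1$. We find $(\HH-L)|Z_zu-au|\le C|u|$. So \eqref{duh} applies to $g=|Z_zu-au|+r^2|u|$, and (b) follows from \eqref{defect}. Statement (c) follows from dominated convergence.
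\end{proof}

We always work in such a set $K$, and we put $\gamma(z)=\NN(z,0^+)$. By (a) and Lemma \ref{lip}, every sequence $u_{z_j,r_j}$ with $r_j\to0$ has a subsequence that converges in $\R^{n+1}$ to a nonzero solution $U$ with $f=0$. By (b),
\begin{equation}\label{pinch}
\begin{gathered}
\text{if }\Lambda_{r_j}^{-1}(z_j'-z_j)\to p\ \text{ and }\ \NN(z_j',sr_j)\to E\ \text{ for all }s\ge1,\\
\text{then $U$ is $E$-homogeneous about $p$.}
\end{gathered}
\end{equation}
In particular the blow-ups at $z$ are $\gamma(z)$-homogeneous. By Lemma \ref{clean}, limits of singular points are singular.

The \emph{spine} of a homogeneous map $U$ is the space of $(\xi,\tau)$ such that $\xi\cdot\nabla U=\tau\partial_tU=0$. If $\xi\cdot\nabla U+2\tau\partial_tU=aU$ in $Q_1$, then $(\xi,\tau)$ lies in the spine, because the three terms have different degrees. In particular, every point about which $U$ is homogeneous lies in the spine.

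\begin{lemma}\label{cones}
Let $U\not\equiv0$ be a $\gamma$-homogeneous solution with $f=0$ and $U(0)=0$. Then its spine does not contain $\R^n\times\{0\}$. If $0$ is singular, then:
\begin{itemize}
\item[(i)] the spine has linear codimension at least two, and either it has parabolic dimension at most $n-1$, or $U$ is a junction;
\item[(ii)] $\gamma\ge3/2$, with equality only if $U$ is a $3$-junction.
\end{itemize}
\end{lemma}

\begin{proof}
If $U$ depends only on $t$, each component is constant where it is positive, so $U\equiv0$. This proves the first claim, and (i) when $U$ depends on $t$. It remains to consider a time-independent $U$ that depends on two variables. Each positivity sector then has opening $\pi/\gamma$. By the inequality $\mu_i\le\sum_{j\ne i}\mu_j$, each side of a sector borders a sector of another component, with the same slope. So $2\gamma$ is an integer, and $U$ is a junction unless $\gamma=1$, in which case $0$ is regular.

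If $\gamma<2$, then $\partial_tU$ is locally bounded and homogeneous of negative degree, so it vanishes. Now (ii) follows from the known elliptic classification \cite{ST}, \cite[Sections 2 and 3]{OV}: a nonzero stationary solution with $f=0$, homogeneous of degree $\gamma\in(0,3/2]$, is either $\ell^+e_i+\ell^-e_j$ with $\ell$ linear and $i\neq j$, or a $3$-junction.
\end{proof}

\section{The size of the free boundary}\label{packing}

We prove the two estimates of Theorem \ref{size} together, using the following notation.
\[
\begin{array}{llll}
\text{Case I:}& S_0=\Sigma\cap K,& d=n,& \mathbb E=\R^{n+1};\\
\text{Case II:}& S_0=\Gamma\cap K\cap\{t=t_0\},& d=n-1,& \mathbb E=\R^n\times\{0\}.
\end{array}
\]
No constant will depend on $t_0$. Given $z,z'\in S_0$ and $r>0$ we write $p=\Lambda_r^{-1}(z'-z)\in\mathbb E$, and we set $\DD(\xi,\tau)=(\xi,\sqrt2\,\tau)$. The first lemma is a two-point estimate of the kind used in \cite{DMSV,Al}.

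\begin{lemma}\label{twopoint}
For $z\in S_0$ and $r\le r_0$ there is an orthogonal projection $\Pi_{z,r}$ of $\mathbb E$, of rank $2$ in Case I and of rank $1$ in Case II, such that
\[
|\Pi_{z,r}\DD p|^2\le C(\rho/r)^C\big(W(z,r)+W(z,\rho)+W(z',\rho)\big)
\]
whenever $z'\in S_0$, $\rho\le r_0$ and $Q_r(z)\subset Q_\rho(z')$.
\end{lemma}

\begin{proof}
Define a quadratic form $q$ on $\mathbb E$ by
\[
q(\DD(\xi,\tau))=\min_{a\in\R}\int_{Q_1}|(\xi\cdot\nabla+2\tau\partial_t-a)u_{z,r}|^2 .
\]
Let $\Pi_{z,r}$ project onto its top two eigenvectors in Case I, and onto its top eigenvector in Case II. There is $\kappa>0$ such that the corresponding eigenvalues are at least $\kappa$ whenever $W(z,r)\le\kappa$. Otherwise, by Proposition \ref{freq}(a),(b) and weak lower semicontinuity, a limit of rescalings would agree in $Q_1$ with a nonzero homogeneous solution whose spine contradicts Lemma \ref{cones}.

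If $W(z,r)>\kappa$ the estimate is trivial. If not, subtract the inequalities (b) at $(z,\rho)$ and $(z',\rho)$. Since $Z_z-Z_{z'}=(x'-x)\cdot\nabla+2(t'-t)\partial_t$, the doubling property (a) gives $q(\DD p)\le C(\rho/r)^C(W(z,\rho)+W(z',\rho))$.
\end{proof}

The next lemma is our substitute for the Reifenberg theorem.

\begin{lemma}\label{gauss}
Let $\mu\ge0$ be a measure with finite support in $S_0$, and let $J(r)=r^{-d}\iint e^{-|p|^2/2}\,d\mu(z)\,d\mu(z')$. Then
\[
rJ'(r)\le3\,r^{-d}\iint|\Pi_{z,r}\DD p|^2e^{-|p|^2/2}\,d\mu(z)\,d\mu(z').
\]
\end{lemma}

\begin{proof}
By scaling and translation let $r=1$ and $S_0\subset\mathbb E$. Set $P_z=({\rm Id}-\Pi_{z,r})\DD$. In both cases $\tr(P_zP_z^T)\le d$. If $\nu$ is the standard Gaussian measure on $\mathbb E$, then
\[
0\le\int\Big|\int e^{iz\cdot\xi}P_z\xi\,d\mu(z)\Big|^2d\nu(\xi)=\iint\big(\tr(P_zP_{z'}^T)-P_zp\cdot P_{z'}p\big)e^{-|p|^2/2}\,d\mu\,d\mu .
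\]
Here $\tr(P_zP_{z'}^T)\le d$ and $P_zp\cdot P_{z'}p\ge|\DD p|^2-\frac32|\Pi_{z,r}\DD p|^2-\frac32|\Pi_{z',r}\DD p|^2$. The claim follows, since $J'(1)=\iint(|\DD p|^2-d)e^{-|p|^2/2}\,d\mu\,d\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{size}]
Let $S\subset S_0$ be $r_1$-separated, and let $\mu$ give mass $r_1^d$ to each of its points. We must bound $\mu(S)$ independently of $r_1$. For a small $\delta\le1/48$, to be chosen, set
\[
\Theta(E)=\sup\Big\{R^{-d}\mu\big(\{z\in Q_R(z_0):\NN(z,R/\delta)\le E\}\big):\ z_0\in\R^{n+1},\ r_1\le R\le\delta r_0\Big\}.
\]
This is finite, and it vanishes for $E<0$. As $\NN$ is bounded, it suffices to show that
\begin{equation}\label{induct}
\Theta(E)\le C\big(1+\Theta(E-\delta)\big),\qquad 0\le E\le\sup\NN,
\end{equation}
with $C$ and $\delta$ independent of $S$, $r_1$ and $E$.

Write $\Theta=\Theta(E)$. Choose $z_0,R$ such that the corresponding set $\mathcal T\subset S$ has $\mu(\mathcal T)\ge\Theta R^d/2$. By the monotonicity of $\NN$, every cylinder of radius $\rho$ carries at most $\Theta\rho^d+Cr_1^d$ of the mass of $\mathcal T$, and the last term is absent if $\rho\ge r_1$. For $z\in\mathcal T$ and $r_1\le r\le R$ put
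\[
\sigma(z,r)=r^{-d}\int_{\mathcal T}e^{-|p|^2/4}d\mu(z')\le C\Theta,\qquad
\overline W(z,r)=\sum_{j\ge0,\ 2^jr\le6R}2^{-j}W(z,2^jr).
\]
The integral of $W$ telescopes, so
\begin{equation}\label{tel}
\int_s^R\overline W(z,r)\,\frac{dr}r\le C\big(E-\NN(z,s)\big).
\end{equation}
Apply Lemma \ref{gauss} to the restriction of $\mu$ to $\mathcal T$, and Lemma \ref{twopoint} with the least admissible $\rho=2^jr$. Since $J(R)\ge c\,\Theta\mu(\mathcal T)$ and $J(r_1)\le C\mu(\mathcal T)$, we obtain
\begin{equation}\label{main4}
c\,\Theta\,\mu(\mathcal T)\le C\mu(\mathcal T)+C\int_{\mathcal T}\int_{r_1}^R\overline W(z,r)\,\sigma(z,r)\,\frac{dr}r\,d\mu(z).
\end{equation}

We claim that, given $\eps>0$, for small $\delta$ we have
\begin{equation}\label{dich}
\NN(z,r)<E-\eps\quad\Longrightarrow\quad\sigma(z,r)\le\eps\Theta+C_{\eps,\delta}\big(1+\Theta(E-\delta)\big).
\end{equation}
Choose $A$ so large that the points outside $Q_{Ar}(z)$ contribute at most $\eps\Theta/2$ to $\sigma$. Covering $Q_{Ar}(z)$ by cylinders of radius $\delta r$, we see that its points with $\NN(z',r)\le E-\delta$ contribute at most $C_{\eps,\delta}(1+\Theta(E-\delta))$. Let $\mathcal T'$ be the set of the remaining points of $\mathcal T$. It is enough to show that, for any fixed $s>0$ and for small $\delta$, the set $\mathcal T'$ is covered by $C_As^{1-d}$ cylinders of radius $sr$. Its contribution is then at most $C_As\Theta+C_{A,s}$, and we take $s$ small.

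Suppose that this fails along a sequence with $\delta\to0$. We may assume that $E$ converges, that $u_{z,r}\to U$, and that the rescaled sets $\mathcal T'$ converge to a compact set $\mathcal T_\infty$. By \eqref{pinch}, $U$ is $E$-homogeneous about every point of $\mathcal T_\infty$. So $\mathcal T_\infty$ lies in a translate of the intersection of the spine with $\mathbb E$. As the covering fails, this intersection has parabolic dimension at least $d$.

In Case I, $U$ is then a translated junction, and the singular point $0$ lies on its axis. In Case II, $U(\cdot,0)$ is a homogeneous function of one variable. It cannot vanish on a half-space, because the upper bound in (a) passes to the limit. So the point $0$, where $U$ vanishes, lies on the translated spine. In both cases $U$ is $E$-homogeneous about $0$. By (c), $\NN(z,r)\to E$, a contradiction. This proves \eqref{dich}.

Split the inner integral in \eqref{main4} according to whether $\NN(z,r)\ge E-\eps$ or not. By \eqref{tel} and \eqref{dich}, $\Theta\le C\eps\Theta+C_{\eps,\delta}(1+\Theta(E-\delta))$, with $C$ independent of $\eps$ and $\delta$. For small $\eps$ this is \eqref{induct}.
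\end{proof}

\section{Junctions and uniqueness of blow-ups}\label{junctions}

In this section we prove parts (iii) and (iv) of Theorem \ref{structure}. We fix $m\ge3$ and set
\[
\gamma=m/2,\qquad\alpha=\gamma-1/2 .
\]
A \emph{Jacobi field} of an $m$-junction $U$ is a bounded caloric section over the complement of the axis in $Q_1$. Writing $\zeta=\varrho e^{i\vartheta}$, sections are functions with $w(\vartheta+2\pi)=(-1)^mw(\vartheta)$.

Jacobi fields arise as follows. Let $u^j,v^j\to U$ be solutions in $Q_1$ with $|u^j-v^j|\le\eps_j$. Suppose that the constants $L$ stay bounded and that the right-hand side of \eqref{kato} is $o(\eps_j)$. By Lemma \ref{clean}, a subsequence of $(\varphi_{u^j}-\varphi_{v^j})/\eps_j$ converges, locally uniformly off the axis, to a Jacobi field $w$. By \eqref{sup}, nothing is lost at the axis:
\begin{equation}\label{lin}
\limsup_j\,\sup_{Q_r}\frac{|u^j-v^j|}{\eps_j}\le C\sup_{Q_{2r}}|w|,\qquad r\le\tfrac12 .
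\end{equation}

\begin{lemma}\label{expand}
If $w$ is a Jacobi field with $|w|\le1$, then in $Q_{1/2}$
\[
w=\re\sum_{l\in\gamma+\mathbb Z,\ 0\le l\le\gamma}\zeta^l\,b_l(\varrho,y,t)+O(\varrho^{\gamma+1}).
\]
Here $b_l$ is caloric when $\varrho$ is viewed as the radial variable of $\R^{2l+2}$. The remainder and the derivatives of the $b_l$ are bounded independently of $w$.
\end{lemma}

\begin{proof}
Expand $w$ in a Fourier series in $\vartheta$. The $l$-th coefficient, divided by $\varrho^l$, is caloric on $\R^{2l+2}\times\R^{n-2}$ away from $\{\varrho=0\}$. It is $O(\varrho^{-l})$, so the singularity is removable and the $L^1$ norm is bounded. Next let $g$ be the $L^2(d\vartheta)$ norm of the sum of the modes with $l\ge l_1:=\gamma+1$. Then $(\HH+l_1^2\varrho^{-2})g\le0$. So $\varrho^{-l_1}g$ is subcaloric on $\R^{2l_1+2}\times\R^{n-2}$, also across $\{\varrho=0\}$, and hence locally bounded. Interior estimates turn this into the pointwise bound.
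\end{proof}

Given $\eta>0$, we say that $u$ is \emph{conical at $z$ below scale $\rho$} if, for every $r\le\rho$, the map $u_{z,r}$ is uniformly within $\eta$ on $Q_1$ of a $\gamma$-homogeneous solution with $f=0$. We say that $u$ is \emph{cylindrical} if these solutions can be taken to be $m$-junctions. The next lemma fixes $\eta$. Its proof is a three-annulus argument in the style of \cite{Si2}.

\begin{lemma}[No slow decay]\label{slow}
There are $\eta,C>0$, depending only on $n,k,m$, with the following property. Let $u,v$ be solutions in $Q_\rho$, with $L\rho^2\le\eta$. Suppose that $u$ is conical and $v$ is cylindrical at $0$ below scale $\rho$. Then $D(r):=\sup_{Q_r}|u-v|$ satisfies
\[
D(r)\le C(r/\rho)^\alpha\big(D(\rho)+\kappa(\rho)\big),\qquad r\le\rho .
\]
Here either $u$ and $v$ have the same reaction term and $\kappa=0$, or $v$ has no reaction term and $\kappa(r)=Lr^2\sup_{Q_r}|u|$.
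\end{lemma}

\begin{proof}
We claim that, for suitable $\theta$ and $\eta$,
\begin{equation}\label{three}
\kappa(r)\le\eta D(r),\quad D(\theta r)>\theta^\alpha D(r)\quad\Longrightarrow\quad D(\theta^2r)>\theta^\alpha D(\theta r).
\end{equation}
Suppose that this fails along a sequence with $\eta\to0$. Normalize so that $r=1$ and $\max(\sup_{Q_1}|u|,\sup_{Q_1}|v|)=1$. Then $u$ and $v$ converge to $\gamma$-homogeneous maps. Since $\theta^\gamma<\theta^\alpha$, we must have $D(1)\to0$. Hence the two limits are the same junction, and the normalized differences converge to a Jacobi field $w$.

By Lemma \ref{expand} and Taylor's formula, $w=P+O(s^\gamma)$ in $Q_s$. Here $P$ lies in a fixed finite-dimensional space, spanned by homogeneous sections of degree at most $\gamma-1$. Let $a=\lim D(\theta)/D(1)\ge\theta^\alpha$. By \eqref{lin}, $a\le C\sup_{Q_\theta}|P|+C\theta^\gamma$, so $\sup_{Q_\theta}|P|\ge ca$ if $\theta$ is small. Then
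\[
\theta^\alpha a\ge\sup_{Q_{\theta^2}}|w|\ge c\,\theta^{\gamma-1}a-C\theta^{2\gamma},
\]
which is false for small $\theta$. This proves \eqref{three}.

For small $\eta$, the suprema of $|u|$ and $|v|$ decrease at least by the factor $\theta^{\gamma-1/4}$ from $Q_r$ to $Q_{\theta r}$. So, if the hypotheses of \eqref{three} held at some $r$, they would hold at all scales $\theta^jr$. We would get $c\,\theta^{j\alpha}\le D(\theta^jr)\le C\theta^{j(\gamma-1/4)}$ for all $j$, which is absurd. Thus for each $r$ either $D(\theta r)\le\theta^\alpha D(r)$ or $D(r)\le\kappa(r)/\eta$. The lemma follows by iteration.
\end{proof}

By Proposition \ref{freq}(b) and compactness, there is $\delta>0$ such that $u$ is conical at $z$ below scale $\rho$ whenever
\begin{equation}\label{pinched}
|\NN(z,r)-\gamma|\le\delta\qquad\text{for all }r\le8\rho .
\end{equation}
We measure the distance from the junctions by the \emph{excess}
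\[
\ee(z,r)=r+\inf\Big\{\sup_{Q_1}|u_{z,r}-U|:\ U\text{ is an $m$-junction}\Big\}.
\]

Fix $d>n-1$ and $\lambda\le1/8$. We call a set $S$ \emph{thin} at $(z,r)$ if $S\cap Q_r(z)$ can be covered by at most $\lambda^{-d}$ cylinders of radius $\lambda r/2$, and \emph{thick} otherwise. We take $\lambda$ so small that $\lambda^{-d}$ cylinders of radius $\lambda/2$ cover the intersection of $\overline Q_1$ with
\begin{itemize}
\item any spine of parabolic dimension at most $n-1$;
\item the zero set, in the axis, of any nonzero polynomial in $(y,t)$ of degree at most $m$.
\end{itemize}
The second requirement can be met because, in a fixed ball of $\R^{n-1}$, the Euclidean $\lambda$-neighbourhood of such a zero set has volume at most $C(n,m)\lambda$ \cite{Wo}. Now let $E$ be a subset of the axis in $\overline Q_1$ that admits no such covering. By compactness, there is a constant independent of $E$ such that
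\begin{equation}\label{remez}
\sup_{Q_1}|P|\le C\sup_E|P|\qquad\text{for all polynomials $P(y,t)$ of degree at most $m$.}
\end{equation}

\begin{lemma}\label{decay}
Let $S\subset\Sigma\cap K$ be a set whose points satisfy \eqref{pinched} with a common $\rho$. There is $C_1\ge1$ and, for each $s\le1/8$, there is $\eps(s)>0$ such that the following holds. If $z\in S$ and $\ee(z,r)\le\eps(s)$, then
\[
\ee(z,sr)\le C_1\,\ee(z,r).
\]
If moreover $m=3$, or $S$ is thick at $(z,sr)$, then $\ee(z,sr)\le C_1s\,\ee(z,r)$.
\end{lemma}

\begin{proof}
Fix $s$ and consider a sequence with $\ee_j=\ee(z_j,r_j)\to0$. Let $u^j=u_{z_j,r_j}$, and choose junctions $U^j$ with $|u^j-U^j|\le\ee_j$ in $Q_1$. After rotations and along a subsequence, the $U^j$ are multiples of their limit $U$. The reaction term of $u^j$ is $O(r_j^2)=o(\ee_j)$. So $(\varphi_{u^j}-\varphi_{U^j})/\ee_j$ converges to a Jacobi field $w$ with $|w|\le1$.

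Lemma \ref{slow}, applied to $u^j$ and $U^j$, gives $|w|\le Cr^\alpha$ in $Q_r$. By Lemma \ref{expand},
\[
w=\re\sum_l\zeta^lP_l(\varrho,y,t)+O(r^{\gamma+1})\qquad\text{in }Q_r,
\]
where $P_l$ is a caloric polynomial, homogeneous of degree $\gamma-l$, and $b_l=P_l+O(r^{\gamma-l+1})$. Thus $|w|\le Cr^\gamma$. The first claim follows from \eqref{lin}, since $\sup_{Q_s}|u^j|\to s^\gamma$.

Suppose now that $S$ is thick at $(z_j,sr_j)$. The rescaled sets $S\cap Q_{sr_j}(z_j)$ converge to a subset $\Lambda_sE$ of the axis, and \eqref{remez} holds for $E$. Let $p\in\Lambda_sE$ be the limit of rescaled points $p_j=(\xi_j,y_j,t_j)$, with $\xi_j\in\mathbb C$. Lemma \ref{slow} at $p_j$ gives
\[
|u^j-U^j(\cdot-\xi_j)|\le Cr^\alpha(\ee_j+|\xi_j|)\qquad\text{in }Q_r(p_j),\quad r\le\tfrac12 .
\]
Divide by $\ee_j+|\xi_j|$. In the limit, $\sigma w+\xi\cdot\nabla\varphi_U=O(r^\alpha)$ in $Q_r(p)$, where $\sigma+|\xi|=1$. As $\nabla\varphi_U$ has degree $\gamma-1<\alpha$, we have $\sigma\ne0$, and so $w=O(r^{\gamma-1})$ at $p$. Therefore $b_l(p)=0$ for $l\le\gamma-2$.

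For these $l$ it follows that $|P_l|\le Cs$ on $E$. By \eqref{remez}, the trace $P_l(0,\cdot)$ has norm at most $Cs$. The heat equation determines the coefficients of $\varrho^2,\varrho^4,\dots$ from the trace, so $P_l$ itself has norm at most $Cs$. If $m=3$ there are no indices $l\le\gamma-2$. In both cases there are $b\in\mathbb C^{n-2}$ and $c\in\mathbb C$ with
\[
\big|w-\re\big((b\cdot y)\zeta^{\gamma-1}+c\,\zeta^\gamma\big)\big|\le Cs^{\gamma+1}\qquad\text{in }Q_{2s}.
\]
The subtracted term is generated by rotating $U$ and multiplying it by a constant. We modify $U^j$ accordingly, by an amount $O(\ee_j)$, and apply \eqref{lin} again.
\end{proof}

The following covering argument is that of Cheeger and Naber \cite{CN}. For $z\in S$, let $\tau(z,j)$ be the number of indices $1\le i\le j$ such that $S$ is thick at $(z,\lambda^i)$.

\begin{lemma}\label{cover}
Let $S$ be bounded and $c\in(0,1)$. The set of $z\in S$ with $\liminf_j\tau(z,j)/j<c$ has parabolic dimension at most $d+(n+2)c+C(n)/|\log\lambda|$.
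\end{lemma}

\begin{proof}
Fix one of the $2^j$ patterns of thin and thick indices, with at most $cj$ thick ones. Cover the points with this pattern, scale by scale, by cylinders of radius $\lambda^i$ centred at such points. A thin index multiplies the number of cylinders by at most $\lambda^{-d}$, and a thick one by at most $C(n)\lambda^{-n-2}$. So $\{\tau(\cdot,j)\le cj\}$ is covered by $C\,C(n)^j\lambda^{-(d+(n+2)c)j}$ cylinders of radius $\lambda^{j+1}$. Each point of our set lies in infinitely many of these sets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}(iv)]
Let $u_{z,r_j}\to U$ be a blow-up, and let $z_j\in Q_{r_j}(z)$ satisfy $\liminf\gamma(z_j)\ge\gamma(z)$. By the continuity and monotonicity of $\NN$, we have $\NN(z_j,sr_j)\to\gamma(z)$ for all $s$. So, by \eqref{pinch},
\begin{equation}\label{split}
\text{the limit points of $\Lambda_{r_j}^{-1}(z_j-z)$ lie in the spine of $U$.}
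\end{equation}

We first apply the usual dimension reduction \cite{Wh} to the singular points $z$ at which no blow-up is a junction. By \eqref{split} and Lemma \ref{cones}, there is $\eps>0$ such that $\{z':\gamma(z')\ge\gamma(z)-\eps\}$ is thin at $(z,r)$ for all $r\le\eps$. Split these points into countably many sets, on each of which $\eps$ is constant and $\gamma(\cdot)$ oscillates by less than $\eps$. Each set is thin at all its points and at all small scales, so Lemma \ref{cover} bounds its dimension.

Every other singular point lies in one of the countably many sets
\[
S=\{z\in\Sigma\cap K:\ \gamma(z)=m/2\text{ and \eqref{pinched} holds}\},\qquad m\ge3,\quad\rho\in\mathbb Q^+ .
\]
We show that $z\in S$ belongs to $\Sigma_m$ if $\liminf_j\tau(z,j)/j\ge c$. This suffices, by Lemma \ref{cover}, since $d-(n-1)$, $c$ and $\lambda$ can be taken arbitrarily small.

Write $\ee_j=\ee(z,\lambda^j)$ and $\tau(j)=\tau(z,j)$. By \eqref{split} and Lemma \ref{cones}, $\ee_j\to0$ along the thick indices. Fix $N$ with $C_1^2\lambda^{cN/2}\le1/2$. If $\ee_j$ is small enough, we apply Lemma \ref{decay} from $j$ to the last thick index in $(j,j+N]$, if there is one, and from there to $j+N$. This gives
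\begin{equation}\label{block}
\ee_{j+N}\le C_1^2\,\lambda^{\tau(j+N)-\tau(j)}\,\ee_j .
\end{equation}
The sequence $\tau(j)-cj/2$ tends to $+\infty$. Let $j_0-1$ be a minimum point of this sequence on a tail. Then $j_0$ is a thick index, and $\tau(j)-\tau(j_0)\ge c(j-j_0)/2-1$ for $j\ge j_0$. Taking the tail far enough makes $\ee_{j_0}$ as small as we like. By \eqref{block} and induction,
\[
\ee_{j_0+iN}\le2^{-i}\lambda^{-1}\ee_{j_0}\qquad\text{for all }i\ge0 .
\]
Finally, $|u_{z,sr}-u_{z,r}|\le C\,\ee(z,r)$ in $Q_1$ for $\lambda^N\le s\le1$. Hence $u_{z,r}$ converges as $r\to0$, and its limit is an $m$-junction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}(iii)]
Every $z_0\in\Sigma_m$ belongs, for some small rational $\rho$, to the set $\cA$ of points at which $u$ is cylindrical below scale $\rho$. We use the coordinates of the blow-up $U$ at $z_0$. By Lindel\"of's theorem it suffices to show that
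\[
|\zeta-\zeta'|\le C(|y-y'|+|t-t'|)\qquad\text{for }z,z'\in\cA\text{ near }z_0 .
\]
If not, there are $z_l,z_l'\to z_0$ in $\cA$ such that $(z_l'-z_l)/|z_l'-z_l|$ tends to a unit vector $e$ of the $\zeta$-plane; the norm here is Euclidean. Apply Lemma \ref{slow} in $Q_r$ to $u(z_l+\cdot)$ and $u(z_l'+\cdot)$, and divide by $|z_l'-z_l|$. Using Lemma \ref{lip}, we get in the limit
\[
|\partial_eu|\le Cs^\alpha M(z_0,r)/r\qquad\text{in }Q_{sr}(z_0),\quad s\le1 .
\]
Letting $r\to0$ gives $|\partial_eU|\le Cs^\alpha$ in $Q_s$. This is impossible, because $\partial_eU$ is nonzero and has degree $\gamma-1<\alpha$.
\end{proof}

\section{Smoothness of triple junctions}\label{triple}

In this section we prove parts (i) and (ii) of Theorem \ref{structure}.

Let $z_0\in\Sigma_3$. By Lemma \ref{cones}(ii) and the continuity of $\NN$, all singular points $z$ near $z_0$ satisfy \eqref{pinched} with $m=3$. Their excess is small at a common scale. Iterating Lemma \ref{decay}, we get $\ee(z,r)\le Cr^{1/2}$. Since $M(z,sr)/M(z,r)=s^{3/2}+O(\ee(z,r))$, it follows that
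\begin{equation}\label{unif}
r^{-3/2}u(z+\Lambda_r\,\cdot)\to Y_z\qquad\text{as }r\to0,\text{ uniformly for $z\in\Sigma$ near $z_0$,}
\end{equation}
where $Y_z$ is a $3$-junction. In particular $Y_z$ depends continuously on $z$, and $\Sigma_3$ is open in $\Sigma$.

We normalize so that $z_0=0$ and $\varphi_{Y_0}=Y(\zeta):=\re\zeta^{3/2}$. After a dilation, all the rescalings in \eqref{unif}, with $z\in\Sigma\cap Q_4$ and $r\le8$, are as close to $Y_0$ as we wish. By Lemma \ref{clean}, any two points of $\Sigma\cap Q_4$ satisfy
\[
|\zeta-\zeta'|\le\delta(|y-y'|+|t-t'|^{1/2}),\qquad\text{with $\delta$ small.}
\]
Each disc $\{|\zeta|\le1\}\times\{(y,t)\}$ that meets $Q_2$ contains a singular point. Otherwise the bundle would be trivial over it, whereas $\varphi$ has exactly three zeros on the boundary circle, all simple. So in $Q_2$ the set $\Sigma$ is a graph $\zeta=h(y,t)$.

Put $\rho=|\zeta-h(y,t)|$, and write $\nabla'$ for the gradient in $\zeta$. By Lemma \ref{clean} and Schauder's estimates, the rescalings of $\varphi$ are close to $Y$ in the parabolic $C^{2+1/2}$ norm away from the axis. Thus $|\nabla'\varphi|$ is comparable to $\rho^{1/2}$, and there are exactly three components and three interfaces. By \eqref{unif}, the normals of the interfaces converge at $z\in\Sigma$ to those of $Y_z$, uniformly in $z$. It remains to prove that $h\in C^\infty$.

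We need a linear estimate of boundary Harnack type. Call a bounded section $w$ \emph{admissible} if, for all $\xi\in\R^2$,
\[
(\HH-L)|w-\xi\cdot\nabla'\varphi|\le|\LL w|
\]
in distributions, also across $\Sigma$. The first derivatives of $\varphi$ are admissible, by \eqref{kato} applied to translates of $u$. By Kato's inequality and truncation, so is every continuous section that tends to zero on $\Sigma$ and has $\LL w\in L^1_{\rm loc}$.

\begin{lemma}\label{harnack}
Let $\eps\in(0,1)$ and let $w$ be admissible in $Q_1$, with $\|w\|_{L^1}\le1$ and $|\LL w|\le\rho^{-1/2-\eps}$. Then there is $\xi:\Sigma\to\R^2$ such that, locally in $Q_1$,
\[
|w-\xi(z)\cdot\nabla'\varphi|\le Cr^{3/2-\eps}\qquad\text{in }Q_r(z),\quad z\in\Sigma,
\]
and the parabolic $C^{1-\eps}$ norm of $\xi$ is at most $C$. The constant does not depend on $w$.
\end{lemma}

\begin{proof}
The heat kernel at time $s$ integrates $\rho^{-1/2-\eps}$ to at most $Cs^{-1/4-\eps/2}$. So the heat potential of $\rho^{-1/2-\eps}1_{Q_r(z)}$ is $O(r^{3/2-\eps})$. In particular $|w|\le C$ locally.

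We claim that there are $\theta,r_1,A_0>0$ as follows. If $z\in\Sigma$, $r\le r_1$, $A\ge A_0$ and $|w|\le Ar^{3/2-\eps}$ in $Q_r(z)$, then
\[
|w-\xi\cdot\nabla'\varphi|\le A(\theta r)^{3/2-\eps}\quad\text{in }Q_{\theta r}(z),\qquad\text{for some }|\xi|\le CAr^{1-\eps}.
\]
Indeed, along a sequence with $r\to0$ and $A\to\infty$, the normalized rescalings of $w$ converge by \eqref{unif} to a Jacobi field of some $Y_z$. By Lemma \ref{expand}, this field equals $\xi\cdot\nabla'\varphi_{Y_z}+O(\theta^{3/2})$ in $Q_{2\theta}$. The claim follows from admissibility and \eqref{sup}, after subtracting the potential of the source, which tends to zero.

Since $\LL\nabla'\varphi=0$, the claim can be iterated, and this gives the expansion. The H\"older bound follows by comparing the expansions at two points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}(i) and (ii)]
At a regular point, write the level set $\{\varphi=s\}$ as a graph $x_1=X(s,x_2,\dots,x_n,t)$. Then $X\in C^{2+1/2}$ solves a quasilinear parabolic equation, in which the reaction enters only through a Lipschitz function of $s$. By difference quotients and Schauder's estimates, $X$ is smooth in the other variables. This proves (i). For (ii) we use a change of variables of the same kind; compare the Legendre transformation in \cite{Kr}.

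\emph{Step 1: straightening.} Write $\varrho=|\zeta|$. For a function $h(y,t)$, let $\widetilde h(\zeta,y,t)$ be its parabolic mollification at scale $\varrho$. We write $g=O(\varrho^a)$ if, on every cylinder of radius $\varrho/4$ centred at distance $\varrho$ from the axis, the scale-invariant $C^{1/2}$ norm of $g$ is at most $C\varrho^a$. We write $O_2$ for the same bound in $C^{2+1/2}$. All bounds are local.

Let $\nu=\nabla Y/|\nabla Y|$. The implicit function theorem, applied at each scale, gives a unique small $\lambda=O_2(\varrho)$ such that
\begin{equation}\label{straight}
X=\zeta+\widetilde h+\lambda\nu\qquad\text{satisfies}\qquad\varphi(X(\zeta,y,t),y,t)=Y(\zeta).
\end{equation}
Both $\lambda$ and $\nu$ are two-valued, but $X$ is single-valued. The map $X-\zeta$ has a small spatial Lipschitz constant, so $\Phi=(X,y)$ is bi-Lipschitz at each time. We use $\Phi$ to identify functions of the old and the new variables. Note that $\rho$ and $\varrho$ are then comparable.

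Let $(g^{ab})=(D\Phi^TD\Phi)^{-1}$. Since $\nabla\varphi=D\Phi^{-T}\nabla Y$, the chain rule gives
\[
\HH\varphi=\EE[X]:=-\nabla'\varphi\cdot(\partial_tX-g^{ab}\partial_{ab}X)-g^{ab}\partial_{ab}Y .
\]
The coefficients of $\EE$ are smooth functions of $(\zeta,DX)$. Those of $\partial_tX$ and $D^2X$ are homogeneous of degree $1/2$ in $\zeta$, and the last term is homogeneous of degree $-1/2$. By \eqref{straight}, $\HH\varphi=\pm f_i(|Y|)$. So \emph{$\EE[X]$ does not depend on $(y,t)$}. As in (i), $\lambda$ is therefore smooth in $(y,t)$ away from the axis. Differentiating $\EE[X]=\HH(Y\circ\Phi^{-1})\circ\Phi$ with respect to $X$, we find that the linearization $\EE'$ at $X$ satisfies
\begin{equation}\label{good}
\EE'\dot X=-\LL w,\qquad w=\dot X\cdot\nabla'\varphi .
\end{equation}

\emph{Step 2: an a priori estimate.} Consider maps of the form $\dot X=\widetilde q+\dot\lambda\nu$, with $q=q(y,t)$. Call $\dot X$ \emph{tame} if $q\in C^{1-\eps}$ and $\dot\lambda=O_2(\varrho^{1-\eps})$ for every $\eps>0$. In that case
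\begin{equation}\label{tame}
D\dot X=O(\varrho^{-\eps}),\qquad D^2\dot X,\ \partial_t\dot X=O(\varrho^{-1-\eps}).
\end{equation}
Suppose that
\begin{itemize}
\item $w=\dot X\cdot\nabla'\varphi$ is admissible;
\item $w=q(z)\cdot\nabla'\varphi+o(r^{1/2})$ in $Q_r(z)$, for each $z\in\Sigma$;
\item $\EE'\dot X=O(\varrho^{-1/2-\eps})$ for every $\eps>0$.
\end{itemize}
Then $\dot X$ is tame, with bounds that depend on $\dot X$ only through $\|w\|_{L^1}$ and the constants in the last condition. Indeed, by \eqref{good}, Lemma \ref{harnack} applies, and necessarily $\xi=q$. So $q\in C^{1-\eps}$, and
\[
|\dot\lambda|=\frac{|w-\widetilde q\cdot\nabla'\varphi|}{|\nu\cdot\nabla'\varphi|}\le C\varrho^{1-\eps}.
\]
As $\EE'$ annihilates constants, $\EE'(\dot\lambda\nu)=O(\varrho^{-1/2-\eps})$. After division by $\nu\cdot\nabla'\varphi$, this is a uniformly parabolic equation for $\dot\lambda$ at each scale. Schauder's estimates give $\dot\lambda=O_2(\varrho^{1-\eps})$.

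\emph{Step 3: first derivatives.} Let $e$ be a coordinate direction among $(y,t)$. Apply Lemma \ref{harnack} to $w=-\partial_e\varphi$, with $\eps=1/10$. Fix $z\in\Sigma$ and put $e'=e+\xi(z)$. Then $|\partial_{e'}u|\le Cr^{1.4}$ in $Q_r(z)$, so
\[
|u(\cdot+se')-u|\le C|s|^{1.7}\qquad\text{in }Q_{|s|}(z).
\]
With $r=|s|^{1.1}$ this gives $M(z+se',2r)\le Cr^{3/2}$. By Lemma \ref{lip}, $|\nabla\varphi|\le Cr^{1/2}$ near $z+se'$, and so $\rho(z+se')\le Cr=o(s)$. Thus $\partial_eh$ exists and equals $\xi$. By \eqref{straight}, $\partial_eX\cdot\nabla'\varphi=w$, and Step 2 shows that $\partial_eX$ is tame.

\emph{Step 4: induction.} Suppose that all $(y,t)$-derivatives of $X$ of orders $1,\dots,j$ are tame. Let $\dot X$ be a difference quotient, in $y$ or $t$, of a derivative of order $j$. It has the form required in Step 2 and is continuous up to the axis, so the first two conditions hold. By \eqref{tame}, $|w|\le C\varrho^{-1/2-\eps}$ uniformly in the increment, which bounds $\|w\|_{L^1}$.

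Apply the same $j$ derivatives and the same difference quotient to $\EE[X]$. The result is zero. It is the sum of $\EE'\dot X$ and of products involving only $(y,t)$-derivatives of $X$ of order at most $j$, or averages of their translates. Since $\EE$ is quasilinear, each product has at most one factor of type $D^2$ or $\partial_t$, and such a factor comes with a coefficient $O(\varrho^{1/2})$. By \eqref{tame}, $\EE'\dot X=O(\varrho^{-1/2-\eps})$ for every $\eps$, uniformly in the increment. By Step 2 the difference quotients are uniformly tame, and hence the derivatives of order $j+1$ are tame. Therefore $h\in C^\infty$.
\end{proof}

\section{Generic regularity}\label{gen}

Throughout this section we are in case (A) or (B). We denote by $\mathcal GF$ the heat potential of a function $F$ extended by zero. We fix $q>n+2$, so that $|\mathcal GF|\le C\|F\|_{L^q(\Omega_T)}$ in $\Omega_T$. The first lemma is standard; see \cite{WZ,AST,LV} for other constructions and uniqueness proofs.

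\begin{lemma}\label{exist}
The solution $u^\psi$ exists and is unique, and $|u^\psi-u^{\psi'}|\le e^{LT}\sup|\psi-\psi'|$. Moreover $u_1^\psi$ has a positive lower bound on $\mathcal O\cap\Omega_T$, where
\[
\mathcal O=B'\times(0,T)\ \text{ in case {\rm(A)}},\qquad\mathcal O=\{x_1>R\}\times(-1,T)\ \text{ in case {\rm(B)}},
\]
for some concentric ball $B'\subset B$ or some $R>0$. In particular $u^\psi$ is nontrivial.
\end{lemma}

\begin{proof}
Solve \eqref{LV} with $p=1$ and the given datum. The solutions are bounded uniformly in $\beta$ and satisfy both inequalities in \eqref{sys}. The terms $\beta v_iv_j$, and so $\HH v_i$, are bounded in $L^1_{\rm loc}$. Hence a subsequence converges a.e.\ to a solution. The bounds $\HH v_i\le C$ and $\HH\widehat v_i\ge-C$ provide barriers, which show that the datum is attained continuously. Uniqueness and the estimate follow from \eqref{kato}.

In case (A) the lower bound follows by continuity. In case (B), the components $u_j$ with $j\ne1$ tend to zero uniformly as $x_1\to+\infty$. We conclude by Duhamel's formula, since $(\HH+L)\widehat u_1\ge-2L\sum_{j\ne1}u_j$.
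\end{proof}

The next lemma says that, for the linearized equation, an interior source can be imitated from $\omega$. We use two known facts about solutions of $\partial_tp+\Delta p+Vp=0$ with $V$ bounded.
\begin{itemize}
\item If $p$ vanishes near $(x,t)$, it vanishes near every point of the connected component of $x$ in the slice of its domain at time $t$ \cite{SS}.
\item If $p$ is bounded on a half-space for $0<t<T'$, belongs to $W^{2,1}_2$ on bounded subsets, and $p(\cdot,0)=0$, then $p\equiv0$ there \cite[Theorem 5.1]{ESS}.
\end{itemize}

\begin{lemma}\label{runge}
Let $u=u^\psi$ and $(x_0,t_0)\in\Sigma$. For small $r$ put $\RR'=\RR\setminus(\overline B_{2r}(x_0)\times\R)$. Let $\Xi$ range over the smooth sections with compact support in $\RR'\cup\mathcal O$, the bundle being trivialized over $\mathcal O$ by $\varphi=u_1$. Then the sections $\LL\Xi$ are dense in $L^q(\RR')$.
\end{lemma}

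\begin{proof}
Let $p\in L^{q'}(\RR')$ annihilate all of them, and extend $p$ and $V$ by zero to $\mathcal O\setminus\Omega_T$. Then $\partial_tp+\Delta p+Vp=0$ in $\RR'\cup\mathcal O$. In case (A), the first fact gives $p=0$ in $\mathcal O$. In case (B), $p$ is bounded on $\{x_1>R+1\}\times(0,T')$ for $T'<T$, by interior estimates. So it vanishes there by the second fact. For a.e.\ $t$ we have $\mathcal H^{n-1}(\Sigma_t)=0$ by Theorem \ref{size}, so the slice of $\RR'$ is connected. By the first fact, $p=0$ a.e.
\end{proof}

Fix $m\ge4$ and a small $\rho>0$, and let $\gamma,\alpha,\eta$ be as in Section \ref{junctions}. Among the pairs $(\psi,z)$ with $\overline Q_\rho(z)\subset\Omega_T$, let $\cA$ be the set of those for which $u^\psi$ is cylindrical at $z$ below scale $\rho$. By Lemma \ref{exist}, $\cA$ is relatively closed. The following proposition is the key step.

\begin{prop}\label{key}
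Let $(\psi_0,z_0)\in\cA$ with $z_0\in\Sigma_m(u^{\psi_0})$, and use the coordinates of the blow-up at $z_0$. There are $\phi\in C_c^\infty(\omega)$, a constant $C$ and a neighbourhood of $(\psi_0,z_0)$ such that
\[
|s|+|\zeta-\zeta'|\le C\big(|y-y'|+|t-t'|\big)
\]
whenever $|s|\le1/C$ and $(\psi,z)$, $(\psi+s\phi,z')$ are points of $\cA$ in this neighbourhood.
\end{prop}

\begin{proof}
Let $u=u^{\psi_0}$, and let $U$ be its blow-up at $z_0=(x_0,t_0)$.

\emph{Step 1: the perturbations.} Let $F\ge0$ be a nonzero smooth function supported near the point $(\zeta,y,t)=(4,0,-1)$, where $\varphi_U>0$. Take $r_j\to0$ and put $M_j=M(z_0,r_j)$. For large $j$, the function $F_j=r_j^{-2}F(\Lambda_{r_j}^{-1}(\cdot-z_0))$ is a section of the bundle of $u$. Lemma \ref{runge} provides sections $\Xi_j$, vanishing on $B_{2r_j}(x_0)\times\R$, such that
\[
\|\LL\Xi_j-F_j\|_{L^q(\Omega_T)}\le1/j .
\]
Let $\phi_j=-\Xi_j|_\omega$. We assume that the conclusion fails for every $\phi_j$, and we derive a contradiction.

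\emph{Step 2: linearization at $u$.} Fix $j$. There are $s_l\to0$ and points $(\psi_l,z_l)$, $(\psi_l+s_l\phi_j,z_l')$ of $\cA$, converging to $(\psi_0,z_0)$, such that
\[
|y_l-y_l'|+|t_l-t_l'|=o(\eps_l),\qquad\eps_l:=|s_l|+\frac{M_j}{r_j}|\zeta_l-\zeta_l'|>0 .
\]
Along a subsequence, $s_l/\eps_l\to\sigma_j$ and $(z_l'-z_l)/\eps_l\to(r_j/M_j)\xi_j$. Here $\xi_j$ lies in the $\zeta$-plane, and $|\sigma_j|+|\xi_j|=1$.

Let $u^l,v^l$ be the solutions corresponding to $\psi_l$ and $\psi_l+s_l\phi_j$. Both converge uniformly to $u$. For large $l$ the section
\[
w_l=(\varphi_{v^l}-\varphi_{u^l}+s_l\Xi_j)/\eps_l
\]
is defined near the support of $\Xi_j$ in $\Omega_T$, and on any given compact subset of $\RR$. It solves
\[
(\HH-V_l)w_l=\frac{s_l}{\eps_l}\big(\LL\Xi_j+(V-V_l)\Xi_j\big),
\]
where $V_l$ is a difference quotient of the reaction term, $|V_l|\le L$ and $V_l\to V$ a.e.

Off the support of $\Xi_j$ we have $|w_l|=|v^l-u^l|/\eps_l$, and this formula extends $|w_l|$ to all of $\Omega_T$. By the choice of $\phi_j$, the extension vanishes on the parabolic boundary. By Kato's inequality, \eqref{kato} and the maximum principle,
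\begin{equation}\label{bound}
|w_l|\le C|\sigma_j|\big(\mathcal G|F_j|+1/j\big)+o(1)\qquad\text{uniformly in }\Omega_T .
\end{equation}
From now on $C$ does not depend on $j$. Note that $\mathcal G|F_j|\le C$ by scaling. A subsequence of $w_l$ converges in $\RR$ to a section $w^j$ with $\LL w^j=\sigma_j\LL\Xi_j$.

Since $\Xi_j$ vanishes on $Q_{2r_j}(z_0)$, estimate \eqref{bound} and Lemma \ref{lip} give
\[
|v^l(z_l'+\cdot)-u^l(z_l+\cdot)|\le C\eps_l\qquad\text{in }Q_{r_j}
\]
for large $l$. Both maps are cylindrical at the origin. We apply Lemma \ref{slow}, divide by $\eps_l$ and let $l\to\infty$. This gives
\begin{equation}\label{fast}
\Big|w^j+\frac{r_j}{M_j}\,\xi_j\cdot\nabla\varphi\Big|\le Cs^\alpha\qquad\text{in }\RR\cap Q_{sr_j}(z_0),\quad s\le1 .
\end{equation}

\emph{Step 3: blow-up.} Let $j\to\infty$, with $\sigma_j\to\sigma$ and $\xi_j\to\xi$. The sections $w^j(z_0+\Lambda_{r_j}\cdot)$ subconverge, off the axis of $U$, to a section $w$. By \eqref{bound} and \eqref{fast},
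\[
\HH w=\sigma F,\qquad|w|\le C|\sigma|\,\mathcal GF,\qquad|w+\xi\cdot\nabla\varphi_U|\le Cs^\alpha\ \text{ in }Q_s .
\]
If $\sigma=0$, then $w=0$ and $|\xi|=1$. This is impossible, as $\xi\cdot\nabla\varphi_U$ has degree $\gamma-1<\alpha$. So $\sigma\ne0$. Since $m\ge4$, we have $|w|\le Cs^{\gamma-1}\le Cs$ in $Q_s$.

Let $l_0=0$ if $m$ is even and $l_0=1/2$ if $m$ is odd, and set
\[
b=\sigma^{-1}\varrho^{-l_0}\int_{-\pi}^{\pi}w\cos(l_0\vartheta)\,d\vartheta .
\]
As in Lemma \ref{expand}, $b$ solves the heat equation on all of $\R^{2l_0+2}\times\R^{n-2}$, now with a nonnegative, nonzero source supported in $\{t<0\}$. It is bounded and vanishes for $t\le-2$. Hence $b(0)>0$. But $|w|\le Cs$ in $Q_s$ forces $b(0)=0$. This contradiction proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
By Theorem \ref{structure}(iv), it suffices to show that $\dimp\Sigma_m(u^\psi)\le n-1$ for each $m\ge4$, outside a negligible set of $\psi$. Every pair $(\psi,z)$ with $z\in\Sigma_m(u^\psi)$ lies in $\cA$ for some rational $\rho$. For fixed $m$ and $\rho$, Lindel\"of's theorem covers these pairs by countably many neighbourhoods $\mathcal V\times K$ as in Proposition \ref{key}, with $\mathcal V$ closed and $K$ compact. Fix one of them, with its direction $\phi$, and put $\cA_\psi=\{z\in K:(\psi,z)\in\cA\}$.

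Let $\psi\in\mathcal X$. As $s$ ranges over a short interval, the set
\[
\{(s,z):\ \psi+s\phi\in\mathcal V,\ z\in\cA_{\psi+s\phi}\}
\]
is a Lipschitz graph over a bounded set of $(y,t)\in\R^{n-1}$. By the coarea formula, $\mathcal H^{n-2}(\cA_{\psi+s\phi})<\infty$ for a.e.\ $s$ with $\psi+s\phi\in\mathcal V$, where Hausdorff measures are now Euclidean. Hence the sets
\[
\mathcal B_{i,j}=\{\psi\in\mathcal V:\ \mathcal H_\infty^{\,n-2+1/i}(\cA_\psi)\ge1/j\},\qquad i,j\ge1,
\]
meet every line parallel to $\phi$ in a null set. They are closed, because $\cA$ is closed and Hausdorff content is upper semicontinuous on compact sets.

For $\psi\in\mathcal V$ outside all the $\mathcal B_{i,j}$, the set $\cA_\psi$ has Euclidean dimension at most $n-2$. A Euclidean ball of radius $r\le1$ is covered by $C/r$ cylinders of radius $r$. Hence $\dimp\cA_\psi\le n-1$.
\end{proof}

\section{Comments and open problems}\label{comments}

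\paragraph{The elliptic setting.} Let $f=0$, and let $\Omega$ be bounded and smooth. Time-independent solutions of \eqref{sys} are the locally energy-minimizing maps into the tree \cite{WZ,OV}. Let $g$ be a continuous segregated datum on $\partial\Omega$, with $g_1\ge c_0>0$ on $\omega=B\cap\partial\Omega$, and define $\mathcal X_0$ as before. As in Lemma \ref{exist}, there is a unique stationary solution $u^\psi$ with boundary values $g+\psi e_1$. We regard its singular set as a subset of $\Omega$. The following is the higher-dimensional counterpart of the planar theorem of \cite{LMNS}.

\begin{thm}\label{elliptic}
Let $n\ge3$. For every $\psi\in\mathcal X_0$ outside a negligible set, the free boundary of $u^\psi$ consists of smooth interfaces and smooth triple junctions, outside a closed set of Hausdorff dimension at most $n-3$.
\end{thm}

\begin{proof}
Theorem \ref{structure} applies to stationary solutions and gives $\dim\Sigma_*\le n-3$. We repeat Section \ref{gen} with time-independent objects, with $\LL=-\Delta$, and with the Newtonian potential in place of $\mathcal G$. Three points change.

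In Lemma \ref{runge}, the section $p$ is harmonic on a connected set and vanishes on an open subset, so it is zero. In Step 3 of Proposition \ref{key}, we have $|w|\le C(1+|x|)^{2-n}$. So $b$ tends to zero at infinity and is the Newtonian potential of its source, which again gives $b(0)>0$. Finally, the Lipschitz graphs now lie over $y\in\R^{n-2}$, so the coarea formula gives $\mathcal H^{n-3}(\cA_{\psi+s\phi})<\infty$ for a.e.\ $s$.
\end{proof}

\paragraph{Initial data on bounded domains.} In case (A) our perturbations act on the lateral boundary and depend on time. We have not proved that it suffices to perturb the initial datum when $\Omega$ is bounded. What is missing is Lemma \ref{runge}, which would require backward uniqueness for the linearized equation on a bundle whose branch set moves and changes topology.

\paragraph{Singularities of codimension three.} For $n\ge3$ one cannot expect to improve the codimension in Theorems \ref{generic} and \ref{elliptic}, since four components meet in codimension three at tetrahedral junctions \cite{Tj}. We do not know whether these are the only generic singularities of that codimension. For $n=2$ it is natural to ask whether the singular times of a generic flow are isolated.

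\begin{thebibliography}{99}\small

\bibitem{Al} O. Alper, On the singular set of free interface in an optimal partition problem, \emph{Comm. Pure Appl. Math.} 73 (2020).

\bibitem{AST} A. Audrito, E. Serra, P. Tilli, A minimization procedure to the existence of segregated solutions to parabolic reaction-diffusion systems, \emph{Comm. Partial Differential Equations} 46 (2021).

\bibitem{CKL} L. Caffarelli, A. Karakhanyan, F.-H. Lin, The geometry of solutions to a segregation problem for nondivergence systems, \emph{J. Fixed Point Theory Appl.} 5 (2009).

\bibitem{CL} L. Caffarelli, F.-H. Lin, Singularly perturbed elliptic systems and multi-valued harmonic functions with free boundaries, \emph{J. Amer. Math. Soc.} 21 (2008).

\bibitem{CN} J. Cheeger, A. Naber, Lower bounds on Ricci curvature and quantitative behavior of singular sets, \emph{Invent. Math.} 191 (2013).

\bibitem{CTV} M. Conti, S. Terracini, G. Verzini, An optimal partition problem related to nonlinear eigenvalues, \emph{J. Funct. Anal.} 198 (2003).

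\bibitem{DWZ1} E. N. Dancer, K. Wang, Z. Zhang, Dynamics of strongly competing systems with many species, \emph{Trans. Amer. Math. Soc.} 364 (2012).

\bibitem{DWZ2} E. N. Dancer, K. Wang, Z. Zhang, The limit equation for the Gross--Pitaevskii equations and S. Terracini's conjecture, \emph{J. Funct. Anal.} 262 (2012).

\bibitem{DMSV} C. De Lellis, A. Marchese, E. Spadaro, D. Valtorta, Rectifiability and upper Minkowski bounds for singularities of harmonic $Q$-valued maps, \emph{Comment. Math. Helv.} 93 (2018).

\bibitem{ESS} L. Escauriaza, G. Seregin, V. \v Sver\'ak, $L_{3,\infty}$-solutions of the Navier--Stokes equations and backward uniqueness, \emph{Russian Math. Surveys} 58 (2003).

\bibitem{FRS} A. Figalli, X. Ros-Oton, J. Serra, Generic regularity of free boundaries for the obstacle problem, \emph{Publ. Math. IH\'ES} 132 (2020).

\bibitem{GS} M. Gromov, R. Schoen, Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one, \emph{Publ. Math. IH\'ES} 76 (1992).

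\bibitem{HKM} M. Hallgren, R. Koirala, Z. Ma, Structure theory of parabolic nodal and singular sets, arXiv:2511.11570.

\bibitem{HS} R. Hardt, L. Simon, Area minimizing hypersurfaces with isolated singularities, \emph{J. Reine Angew. Math.} 362 (1985).

\bibitem{HJ} Y. Huang, W. Jiang, The nodal sets of solutions to parabolic equations, arXiv:2406.05877.

\bibitem{Ko} R. Koirala, Parabolic rectifiable Reifenberg for measures, arXiv:2610.35809.

\bibitem{Kr} B. Krummel, Constant frequency and the higher regularity of branch sets, arXiv:1410.7339.

\bibitem{KW} B. Krummel, N. Wickramasekera, Fine properties of branch point singularities: two-valued harmonic functions, arXiv:1311.0923.

\bibitem{LV} F. Lai, B. Velichkov, Uniqueness, asymptotics and rate of convergence of solutions to parabolic segregated systems, arXiv:2612.15736.

\bibitem{LMNS} F. Lanzara, E. Montefusco, V. Nesi, E. Spadaro, Generic configurations in 2D strongly competing systems, arXiv:2411.19867.

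\bibitem{LW} Y. Li, Z. Wang, Minimal hypersurfaces for generic metrics in dimension 8, \emph{Invent. Math.} (2025).

\bibitem{LSSW} F.-H. Lin, A. Segatti, Y. Sire, C. Wang, Heat flow of harmonic maps into CAT(0)-spaces, arXiv:2601.18046.

\bibitem{NV} A. Naber, D. Valtorta, Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps, \emph{Ann. of Math.} 185 (2017).

\bibitem{OV} R. Ognibene, B. Velichkov, Structure of the free interfaces near triple junction singularities in harmonic maps and optimal partition problems, arXiv:2412.00781.

\bibitem{Po} C.-C. Poon, Unique continuation for parabolic equations, \emph{Comm. Partial Differential Equations} 21 (1996).

\bibitem{Tj} \emph{Regularity of $T$-junctions in the optimal partition problem}, preprint, arXiv:2612.13914.

\bibitem{SS} J.-C. Saut, B. Scheurer, Unique continuation for some evolution equations, \emph{J. Differential Equations} 66 (1987).

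\bibitem{Si2} L. Simon, Isolated singularities of extrema of geometric variational problems, in \emph{Harmonic Mappings and Minimal Immersions}, Lecture Notes in Math. 1161, Springer, 1985.

\bibitem{Si1} L. Simon, Cylindrical tangent cones and the singular set of minimal submanifolds, \emph{J. Differential Geom.} 38 (1993).

\bibitem{Sn} S. Snelson, Regularity and long-time behavior of nonlocal heat flows, \emph{Calc. Var. Partial Differential Equations} 54 (2015).

\bibitem{ST} N. Soave, S. Terracini, Liouville theorems and 1-dimensional symmetry for solutions of an elliptic system modelling phase separation, \emph{Adv. Math.} 279 (2015).

\bibitem{TT} H. Tavares, S. Terracini, Regularity of the nodal set of segregated critical configurations under a weak reflection law, \emph{Calc. Var. Partial Differential Equations} 45 (2012).

\bibitem{WZ} K. Wang, Z. Zhang, Some new results in competing systems with many species, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 27 (2010).

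\bibitem{Wa} N. A. Watson, \emph{Introduction to Heat Potential Theory}, Amer. Math. Soc., 2012.

\bibitem{Wh} B. White, Stratification of minimal surfaces, mean curvature flows, and harmonic maps, \emph{J. Reine Angew. Math.} 488 (1997).

\bibitem{Wo} R. Wongkew, Volumes of tubular neighbourhoods of real algebraic varieties, \emph{Pacific J. Math.} 159 (1993).

\bibitem{ZZ} H.-C. Zhang, X.-P. Zhu, Lipschitz regularity of harmonic map heat flows into CAT(0) spaces, arXiv:2601.20579.

\end{thebibliography}

\end{document}
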